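\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\bS}{\mathbb S}
\newcommand{\step}[1]{\medskip\noindent\textsl{\textbf{#1}}\ }

\begin{document}

\title[Collision of a ball with a wall in a viscous gas]{Finite-time collision of a rigid ball with a no-slip wall for the full compressible Navier--Stokes equations in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
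In this paper we prove that a rigid ball moving freely in a viscous, heat-conducting ideal gas can hit the wall of its container in finite time and with nonzero speed, although the gas adheres to both surfaces. This is known to be impossible for a ball above a plane wall in an incompressible viscous fluid. The solution is classical and free of vacuum up to the contact. The velocity and the temperature stay bounded, and the density blows up at the contact point at an explicit rate. The initial distance is assumed small, but no symmetry is imposed, and the mass of the ball, the pressure and the transport coefficients are arbitrary. The result also holds for isothermal gases. Earlier collision results for compressible Newtonian fluids with the no-slip condition required a body with a non-smooth tip.
\end{abstract}

\maketitle

\section{Introduction}

We consider a homogeneous rigid ball of radius one in a bounded container $\Omega\subset\mathbb R^3$ filled with a viscous, heat-conducting gas. The motion is governed by the full compressible Navier--Stokes equations, coupled with Newton's laws:
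\begin{equation}\label{FNS}
\left\{
\begin{aligned}
&D_t\rho+\rho\dv u=0 &&\text{in }\F(t),\\
&\rho D_tu+\nabla p=\dv\bS &&\text{in }\F(t),\\
&c_v\rho D_t\theta+p\dv u=\bS:\nabla u+\kappa\Delta\theta &&\text{in }\F(t),\\
&u=0,\quad\theta=1 &&\text{on }\partial\Omega,\\
&u=u_S:=\dot c+\omega\times(x-c),\quad\theta=1 &&\text{on }\partial\B(t),\\
&M_S\ddot c=\textstyle\int_{\partial\B(t)}(\bS-p\mathbb I)n\,dS,\\
&I_S\dot\omega=\textstyle\int_{\partial\B(t)}n\times(\bS-p\mathbb I)n\,dS.
\end{aligned}
\right.
\end{equation}
Here $\rho,u,\theta$ are the density, velocity and temperature of the gas, and $D_t=\partial_t+u\cdot\nabla$. The ball $\B(t)$ has centre $c(t)$, angular velocity $\omega(t)$, mass $M_S>0$, moment of inertia $I_S>0$ and outer normal $n=x-c$. The gas occupies $\F(t)=\Omega\setminus\overline{\B(t)}$. The temperature of the solids is taken as the unit.

The gas is Newtonian and ideal:
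$$
\bS=\mu(\nabla u+(\nabla u)^\intercal)+\lambda\dv u\,\mathbb I,\qquad p=R\rho\theta,
$$
with constants $\mu,\kappa,R,c_v>0$ and $2\mu+3\lambda\ge0$. We write $\nu=2\mu+\lambda$ and $\cL u=\dv\bS$. By the \emph{isothermal system} we mean \eqref{FNS} with the third equation replaced by $\theta\equiv1$.

Our aim is to decide whether the ball can reach the wall. For an incompressible fluid the answer is negative, a fact known as the no-collision paradox. When the distance $h$ to a plane wall is small, the Stokes drag is of order $|\dot h|/h$ (Cox and Brenner \cite{CB}), so no finite momentum can close the gap. Absence of contact for the Navier--Stokes equations was proved by Hesla \cite{Hes} and Hillairet \cite{Hil} in two dimensions, and by Hillairet and Takahashi \cite{HT} for a ball above a plane. Contact is recovered by changing the geometry or the boundary condition. G\'erard-Varet and Hillairet \cite{GH} treated bodies with a $C^{1,\beta}$ tip, Hillairet and Takahashi \cite{HT2} found grazing contact in a special cavity, and G\'erard-Varet, Hillairet and Wang \cite{GHW} allowed slip.

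For compressible fluids, Desjardins and Esteban \cite{DE} constructed weak solutions up to a possible contact, and Feireisl \cite{Fei} constructed global ones regardless of contact. Strong solutions with the body away from the wall were obtained by Boulakia and Guerrero \cite{BG} and, with heat conduction, by Haak, Maity, Takahashi and Tucsnak \cite{HMTT}. In one dimension a piston does not reach the end of its cylinder \cite{MTT}. The results closest to ours are those of Jin, Ne\v casov\'a, Oschmann and Roy \cite{JNOR} and of Ne\v casov\'a and Oschmann \cite{NO}. For Newtonian gases they prove collision of a heavy body with a $C^{1,\beta}$ tip, where $\beta$ is small. As in \cite{GH}, the contact is caused by the shape of the tip, and a ball is not covered. On the formal side, gas lubrication theory predicts that a rapidly squeezed film is trapped and compressed instead of being expelled \cite{Lan}, and the role of compressibility in collisions of spheres was studied in \cite{KS,GCK}. To our knowledge, it has remained open whether a ball can hit a no-slip wall in a compressible Navier--Stokes flow.

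We show that it can. A ball that starts close enough to the wall, with the gas in the gap near an explicit profile, reaches the wall with almost all of its initial velocity. The ball may be arbitrarily light and arbitrarily slow. The force on it is only $O(\log(1/h))$. The main task is to prove that the solution stays regular while the domain pinches and the density tends to infinity.

We take our starting point from the work of Liu and Yuan \cite{LY} on the vacuum free boundary problem for the same gas; see also \cite{GWW}. They follow the particles, so that the density enters the two parabolic equations as a weight in front of the time derivatives. This weight may degenerate, because Hardy's inequality lets the dissipation control the solution in its place. Tangential derivatives are estimated first, and normal derivatives are then recovered from the equations. Our observation is that a compressed film is, in this sense, almost a vacuum. In a gap of width $H$, on the time scale on which the gap closes, the weight is not $\rho$ but the mass per unit area $\rho H$. This stays small although $\rho$ blows up. Inertia and pressure are then both dominated by the dissipation.

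The bound for $\rho H$ is not perturbative, since the accumulated strain is infinite. We show that tangential derivatives gain a power of $H$, so that each vertical column of gas keeps its mass. The normal derivative of the density is controlled by an effective velocity, a device that goes back to Kanel' \cite{Kan} and is related to the boundary estimates of Matsumura and Nishida \cite{MN}. Our energy iteration in the gap is a parabolic relative of the one used for elliptic systems in narrow regions in \cite{LLBY}.

Section 2 contains the Lagrangian formulation and the main theorem. Section 3 collects the inequalities and linear estimates. The a priori estimates are proved in Section 4, and the solution is constructed in Section 5.

\section{Results}

\subsection{Lagrangian formulation}

Let $\eta$ be the flow map, $\eta_t=u\circ\eta$ and $\eta(0)=\mathrm{Id}$. Put $J=\det D\eta$, $v=u\circ\eta$ and $\vartheta=\theta\circ\eta$. Then $\rho\circ\eta=\rho_0/J$, and on the fixed domain $\F(0)$
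\begin{equation}\label{Lag}
\left\{
\begin{aligned}
&\rho_0v_t+J\nabla_\eta(R\rho_0\vartheta/J)=J\dv_\eta\bS_\eta[v],\\
&c_v\rho_0\vartheta_t+R\rho_0\vartheta\dv_\eta v=J\,\bS_\eta[v]:\nabla_\eta v+\kappa J\Delta_\eta\vartheta .
\end{aligned}
\right.
\end{equation}
The subscript $\eta$ marks the pull-back of an Eulerian operator. The boundary conditions are $\vartheta=1$ on $\partial\F(0)$, $v=0$ on $\partial\Omega$, and $v=\dot c+\omega\times O(t)(x-c(0))$ on $\partial\B(0)$, where $O(t)$ is the rotation generated by $\omega$.

We call a solution on $[0,T]$ \emph{classical with exponent $\alpha$} if $\overline{\B(t)}\subset\Omega$, the map $\eta(t)$ is a diffeomorphism onto $\overline{\F(t)}$, $\vartheta>0$, and
$$v,\vartheta\in C^{2+\alpha,1+\alpha/2}\big(\overline{\F(0)}\times[0,T]\big).$$
The data are \emph{compatible} if the boundary conditions and their first time derivatives hold at $t=0$, with $v_t,\vartheta_t,\ddot c,\dot\omega$ computed from the equations.

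\subsection{The gap and the scaled norms}

We assume that $\Omega$ is smooth, that $\Omega\cap\{|x|<1\}=\{|x|<1,\ x_3>0\}$, and that the closed unit ball centred at $e_3$ lies in $\Omega\cup\{0\}$. Fix $M_0\ge1$. In all motions considered below, $c$ is close to $e_3$ and $|\dot c|+|\omega|\le2M_0$. We denote by $C_0$ any constant depending only on $M_0$, $\Omega$ and the physical constants. A bar denotes the horizontal part of a vector; in particular $\bn=(\partial_1,\partial_2)$.

The distance from the ball to the wall is $h=c_3-1$, and $h_0=h(0)$. Set
$$
y=x-(\bar c,0),\qquad H=h+|y|^2,\qquad m=h_0+H .
$$
The \emph{gap} is the set $\{|\bar y|<1/2,\ 0<x_3<b\}$, where
$$
b=h+1-\sqrt{1-|\bar y|^2}.
$$
It contains all points of the gas with $H<1/4$, and $b\le H\le3b$ in it. We write $\zeta=x_3/b$. The function $m$ is the expected size of $\rho H$.

At a point $P_*=(x_*,t_*)$, with $H_*=H(P_*)$ and $m_*=m(P_*)$, we use the scaled variables
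$$
\xi=\frac{x-x_*}{H_*},\qquad s=\frac{t-t_*}{m_*H_*},
$$
and the sets
$$
Q_L(P_*)=\big\{(x,t):\ t\ge0,\ x\in\overline{\F(t)},\ |\xi|\le L,\ -L^2\le s\le0\big\}.
$$
Since $|\nabla H|\le2\sqrt H$ and $|H_t|\le C_0$, there is $\epsilon_0>0$ such that
\begin{equation}\label{slow}
H_*/2\le H\le2H_*\quad\text{on }Q_L(P_*)\quad\text{whenever }L^2m_*\le\epsilon_0 .
\end{equation}
Moreover, $\operatorname{dist}(x,\partial\Omega)+\operatorname{dist}(x,\partial\B)\ge H/C_0$. We fix a small $r_0>0$ such that \eqref{slow} applies to every $Q_{4r_0}$, and such that no $Q_{4r_0}$ meets both the wall and the ball. We call $Q_{r_0}(P_*)$ the \emph{cell} of $P_*$.

For $0<\beta<1$, let $|f|_\beta(P_*)$ be the supremum of $|f|$ on the cell plus its $\beta$-H\"older seminorm there, for the distance $|\xi-\tilde\xi|+|s-\tilde s|^{1/2}$. Put
$$
|f|_{1+\beta}=|f|_\beta+|\nabla_\xi f|_\beta,\qquad
|f|_{2+\beta}=|f|_{1+\beta}+|\nabla_\xi^2f|_\beta+|\partial_sf|_\beta .
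$$
When $t_*=0$ the term $\partial_sf$ is omitted. Finally, $\|f\|_{10}(P_*)$ is the $L^{10}(d\xi\,ds)$ norm on the cell. All these norms are functions of the point, and inequalities between them are meant pointwise.

\subsection{Main theorem}

Let $\mathbf V=\dot c(0)-\omega(0)\times e_3$ be the initial velocity of the lowest point of the ball, and put
$$
V=-\mathbf V_3=-\dot h(0),\qquad \Lambda=\nu V^2+\mu|\bar{\mathbf V}|^2 .
$$
In the gap we compare the flow with the profiles
$$
U=\zeta u_S,\qquad \Theta=1+\frac{\Lambda}{2\kappa}\zeta(1-\zeta).
$$
Statements involving $U$, $\Theta$ or $\zeta$ are made for $H\le1/10$. For the ball we assume
\begin{gather}
c(0)=(1+h_0)e_3,\qquad |\dot c(0)|+|\omega(0)|\le M_0,\qquad V\ge1/M_0,\label{d1}\\
\Lambda\le\kappa/4.\label{d2}
\end{gather}
For the gas we assume, with $p_0=R\rho_0\theta_0$,
\begin{equation}\label{d3}
\begin{gathered}
M_0^{-1}\le\rho_0,\theta_0\le M_0,\qquad |H\nabla p_0|_{1/2}\le M_0\sqrt H,\\
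|(u_0,\theta_0)|_{3/2}+h_0^{1/16}|(u_0,\theta_0)|_{5/2}\le M_0,\\
|(u_0-U,\theta_0-\Theta)|_{3/2}+h_0^{1/16}|(u_0-U,\theta_0-\Theta)|_{5/2}\le M_0\sqrt H .
\end{gathered}
\end{equation}

\begin{Thm}\label{main}
There are $\alpha\in(0,1)$, $h_*>0$ and $C>0$, depending only on $M_0$, $\Omega$ and the physical constants, with the following property. Let $0<h_0\le h_*$, and let compatible data satisfy \eqref{d1}--\eqref{d3}. Then \eqref{FNS} has a unique maximal classical solution with exponent $\alpha$. It is defined on an interval $[0,T_*)$ with $T_*\le2h_0/V$, and
\begin{equation}\label{hit}
\lim_{t\to T_*}h(t)=0,\qquad \lim_{t\to T_*}\dot h(t)\le-V+Ch_0\log(1/h_0)<0 .
\end{equation}
Moreover, for $0\le t<T_*$,
\begin{equation}\label{bounds}
\begin{gathered}
|u|+\theta+\theta^{-1}\le C,\qquad |\ddot c|+|\dot\omega|\le C\log(1/h),\\
C^{-1}\Big(1+\frac{h_0}H\Big)\le\rho\le C\Big(1+\frac{h_0}H\Big).
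\end{gathered}
\end{equation}
The same holds for the isothermal system, with $\Theta\equiv1$ and without \eqref{d2}.
\end{Thm}

\begin{Rem}\label{data}
Such data exist for every constant pressure $p_0>0$ and all $\dot c(0),\omega(0)$ satisfying $V>0$ and \eqref{d2}, with $M_0$ independent of $h_0$.

Indeed, take smooth $\tilde u$ and $\tilde\theta\ge1$ with the correct boundary values, given by the formulas for $U$ and $\Theta$ where $H\le1/5$, and with derivatives bounded uniformly in $h_0$ elsewhere. The force and torque produced by $(\tilde u,p_0)$ are $O(\log(1/h_0))$. So is the resulting acceleration field $\mathbf a_S$ of the ball. Near the wall put $\mathbf a_S=0$.

Let $d$ be the distance to one boundary component, let $\chi$ be a cut-off equal to one near zero, and let $\epsilon=\log^{-2}(1/h_0)$. Near each component we add $\frac12d^2\chi(d/(\epsilon H))(k_u,k_\theta)$ to $(\tilde u,\tilde\theta)$, where
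\begin{align*}
k_u&=\big(\mu\mathbb I+(\mu+\lambda)\nabla d\otimes\nabla d\big)^{-1}\big(p_0\mathbf a_S/R-\cL\tilde u\big),\\
k_\theta&=-\Delta\tilde\theta-\kappa^{-1}\big(\bS[\tilde u]:\nabla\tilde u-p_0\dv\tilde u\big).
\end{align*}
This defines $(u_0,\theta_0)$, and we set $\rho_0=p_0/(R\theta_0)$. The correction changes neither the boundary values nor the boundary stress, and it makes the data compatible. By \eqref{zeta} below and the choice of $\Lambda$, we have $|\nabla^j(k_u,k_\theta)|\le CH^{-j-3/2}\log(1/h_0)$ for $j\le3$. Hence the correction has $|\cdot|_r\le C\epsilon^{2-r}\sqrt H\log(1/h_0)$ for $r\le5/2$, and \eqref{d3} follows.
\end{Rem}

\begin{Rem}
Oblique impact and spin are allowed. If \eqref{d2} is strict, the hypotheses persist, with $2M_0$ in place of $M_0$, under small compatible perturbations of $\rho_0,u_0,\theta_0,\dot c(0),\omega(0)$. Condition \eqref{d2} limits the viscous heating. For air at room temperature it allows speeds up to about $200$ m/s.
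\end{Rem}

\begin{Rem}
We do not treat a ball that starts far from the wall, the isentropic laws $p=\rho^\gamma$ with $\gamma>1$, or the motion after the contact.
\end{Rem}

\section{Preliminaries}

\subsection{Hardy's inequality}

\begin{Lem}\label{Hardy}
If $z\in H^1$ vanishes on the wall, then on almost every vertical segment across the gap
$$
\int_0^b\frac{|z|^2}{H^2}\,dx_3\le4\int_0^b|\partial_3z|^2\,dx_3 .
$$
\end{Lem}

\begin{proof}
Since $x_3\le b\le H$, this follows from the classical inequality with the weight $x_3^{-2}$.
\end{proof}

\subsection{Differentiation of $H$, $b$ and $\zeta$}

In the gap $|\nabla b|\le C_0\sqrt H$, the higher spatial derivatives of $b$ are bounded, and $b_t=\dot h-\dot{\bar c}\cdot\bn b$. Hence
\begin{equation}\label{DtH}
|D_tH-\dot h|+|D_tb-\dot h|\le C_0(1+|u|)\sqrt H ,
\end{equation}
where the bound for $D_tH$ holds in the whole gas. For $i\le1$ and $k\le5$,
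\begin{equation}\label{zeta}
\partial_3\zeta=\frac1b,\qquad |\partial_t^i\nabla^k\zeta|\le C_0H^{-i-k},\qquad |\partial_t^i\nabla^k\bn\zeta|\le C_0H^{-i-k-1/2}.
\end{equation}
Since $\partial_3^2\zeta=0$, both $\nabla^2\zeta$ and $\cL U$ are $O(H^{-3/2})$. A direct computation gives
\begin{equation}\label{Uzeta}
\zeta_t+U\cdot\nabla\zeta=\frac\zeta b\Big[(\omega\times y)_3+(\dot{\bar c}-\zeta\bar u_S)\cdot\bn b\Big],
\end{equation}
and the gradient of the right-hand side is $O(H^{-3/2})$.

\subsection{Linear estimates}

In this subsection $(\rho,u,c)$ comes from a classical solution on $[0,T]$ for which $h$ is decreasing and
\begin{equation}\label{linhyp}
\frac{\rho H}m+\frac m{\rho H}+H|\nabla\log\rho|+|u|_{5/4}+\|\dot c\|_{C^{3/4}[0,T]}\le K .
\end{equation}
Let $\A$ be either $\cL$ or $(\kappa/c_v)\Delta$, and let $0<\beta\le1/2$. We consider weak solutions, with $|z|_{1+\beta}$ bounded, of
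\begin{equation}\label{lin}
\rho D_tz-\A z=H^{-2}f+\dv(H^{-1}G),\qquad z=0\ \text{on }\partial\F(t).
\end{equation}
Both conditions are required only in the region appearing in each estimate. Put
$$
\N=\|f\|_{10}+|G|_\beta+\mathbf 1_{\{t=0\}}|z|_{1+\beta}.
$$

\begin{Lem}\label{Schauder}
With a constant $C$ depending on $K$ and $\beta$, but not on $h_0$, $T$ or $P_*$,
\begin{equation}\label{S1}
|z|_{1+\beta}(P_*)\le C\|z\|_{L^2(Q_{2r_0}(P_*);\,d\xi ds)}+C\sup_{Q_{3r_0}(P_*)}\N .
\end{equation}
If $\beta\le1/4$, $G=0$ and $z\in C^{2+\beta,1+\beta/2}$, then
\begin{equation}\label{S2}
|z|_{2+\beta}(P_*)\le C\sup_{Q_{3r_0}(P_*)}\big(|z|+|f|_\beta+\mathbf 1_{\{t=0\}}|z|_{2+\beta}\big).
\end{equation}
\end{Lem}

\begin{proof}
In the scaled variables, with $\hat\rho=\rho H_*/m_*$, the equation reads
\begin{equation}\label{scaled}
\hat\rho\,(\partial_s+m_*u\cdot\nabla_\xi)z-\A_\xi z=(H_*/H)^2f+\dv_\xi\big((H_*/H)G\big).
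\end{equation}
By \eqref{linhyp} and the continuity equation, $\hat\rho$ and $1/\hat\rho$ are uniformly bounded and Lipschitz in $(\xi,s)$. The scaled boundaries are uniformly smooth. If $Q_{4r_0}$ meets the ball, we translate with the ball. This fixes the boundary and replaces $u$ by $u-\dot c$.

After division by $\hat\rho$, we have a strongly parabolic system in a fixed domain, with Lipschitz leading coefficients and a $\frac14$-H\"older drift. Now \eqref{S1} is the local Schauder estimate for the Dirichlet problem in divergence form \cite{Cam,Sch}. A source in $L^{10}$ is admissible there for $\beta\le1-5/10$. The estimate \eqref{S2} is the local Schauder estimate in non-divergence form \cite{Sol}.
\end{proof}

In the gap, the dissipation removes the first term on the right of \eqref{S1}.

\begin{Lem}\label{gap}
There are $\delta_0,C>0$, depending on $K$ and $\beta$, with the following property. Let $h_0\le\delta\le\delta_0$, and let $\Phi$ be a finite sum of positive multiples of functions $H^ih^{-j}$ with $0\le i\le1$ and $j\ge0$. Then
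$$
\sup_{H\le\delta}\frac{|z|_{1+\beta}}\Phi\le C\sup_{H\le2\delta}\frac\N\Phi+\sup_{\delta\le H\le2\delta}\frac{|z|}\Phi .
$$
\end{Lem}

\begin{proof}
Let $L\ge1$ and $(9L)^2m_*\le\min(\epsilon_0,1)$, and put $N=\sup_{Q_{9L}}\N$. For $r\in\{L,2L,4L\}$, let $\chi$ be a parabolic cut-off which equals one on $Q_r$ and is supported in $Q_{2r}$. Then
$$|\nabla_\xi\chi|^2+|(\partial_s+m_*u\cdot\nabla_\xi)\chi|\le Cr^{-2}.$$
Test \eqref{scaled} with $\chi^2z$. By the continuity equation, the first term gives $\frac12\frac d{ds}\int\hat\rho\chi^2|z|^2$, up to an error bounded by $Cr^{-2}\int|z|^2$. After integrating in $s$ we discard its value at the final time. Since $\mu+\lambda>0$, we obtain
$$
\iint|\nabla_\xi(\chi z)|^2\le Cr^{-2}\iint_{Q_{2r}}|z|^2+C_LN\|\chi z\|_{L^2}+C_LN^2 .
$$
By Lemma \ref{Hardy} and \eqref{slow}, the left-hand side is at least $\frac1{16}\|\chi z\|_{L^2}^2$. Therefore
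$$
\iint_{Q_r}|z|^2\le CL^{-2}\iint_{Q_{2r}}|z|^2+C_LN^2 .
$$
The scaled gap has height at most $2$, so $Q_{8L}$ has measure at most $CL^4$. Using the last inequality three times, and then \eqref{S1}, we find
$$
|z|_{1+\beta}(P_*)\le CL^{-1}\sup_{Q_{8L}}|z|+C_LN ,
$$
with $C$ independent of $L$. Fix $L$ so that $C/L\le1/4$. Then fix $\delta_0$ so that the condition on $m_*$ holds when $m_*\le2\delta_0$. If $H_*\le\delta$, then $H\le2\delta$ and $\Phi\le2\Phi(P_*)$ on $Q_{9L}$. Divide by $\Phi(P_*)$ and take the supremum. The supremum on the left is finite because $h(T)>0$, so it can be absorbed.
\end{proof}

\section{A priori estimates}

Write $\ell=\log\rho$. From \eqref{d2}, \eqref{d3} and $\rho_0=p_0/(R\theta_0)$, the initial value $\ell_0$ satisfies
\begin{equation}\label{l0}
|H\nabla\ell_0|_{1/2}\le C_0,\qquad |H\bn\ell_0|_{1/2}\le C_0\sqrt H,\qquad b|\partial_3\ell_0|\le\tfrac18+C_0\sqrt H,
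\end{equation}
the last inequality in the gap. This section is devoted to the following statement.

\begin{Prop}\label{prop}
There is $C_0$ with the following property. For every $K_1\ge1$ there are $\alpha\in(0,1/20]$ and $C_1$ such that, for every $K_2\ge1$ and all sufficiently small $h_0$, the following holds. Suppose that a classical solution with exponent $\alpha$, and with data as in Theorem \ref{main}, satisfies on $[0,T]$
\begin{gather}
|\dot c-\dot c(0)|+|\omega-\omega(0)|\le V/2,\label{A1}\\
b|\partial_3\ell|\le1/2\quad\text{where }H\le h_0^{1/3},\label{A2}\\
\frac{\rho H}m+\frac m{\rho H}+H|\nabla\ell|+\frac1\theta+|u|_{5/4}+|\theta|_{5/4}\le K_1,\label{A3}\\
|H\nabla\ell|_\alpha+H^{-1/4}|H\bn\ell|_\alpha\le K_2.\label{A4}
\end{gather}
Then these four inequalities hold with the right-hand sides $C_1h_0\log(1/h_0)$, $2/5$, $C_0$ and $C_1$, respectively.
\end{Prop}

In the proof, $C_1$ may depend on $K_1$, but not on $\alpha$ or $K_2$, while $C_2$ may depend on all three. None of the constants depends on $h_0$ or $T$. We write $o(1)$ for a quantity that tends to zero with $h_0$, uniformly in $T$ and in the point, when $K_1,\alpha,K_2$ are fixed. The exponent $\alpha$ is chosen in \eqref{alpha}.

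Section 4.1 treats the ball. Sections 4.2 and 4.3 treat the velocity and the temperature, and Section 4.4 treats the density. For the isothermal system one omits the estimates of $\theta$; then \eqref{d2} is not used.

\subsection{The motion of the ball}

By \eqref{A1}, $V/2\le-\dot h\le3V/2$. Hence $T\le2h_0/V$, and for every interval $I\subset[0,T]$,
\begin{equation}\label{hint}
\int_Ih^{-\sigma}\,dt\le C_0|I|^{1-\sigma}\qquad(0\le\sigma\le7/8).
\end{equation}
Put $\mathbf a=(\ddot c,\dot\omega)$. By \eqref{A3}, $|\bS|_{1/4}+|p|_{1/4}\le C_1/H$, so
\begin{equation}\label{force}
|\mathbf a|\le C_1\int_{\partial\B(t)}\frac{dS}H\le C_1\log(1/h).
\end{equation}
Integration gives the asserted improvement of \eqref{A1}. It also shows that $\mathbf a$ is bounded by $C_1$ in $L^{10}(0,T)$. Thus $(\dot c,\omega)$ is bounded in $C^{3/4}$, and \eqref{linhyp} holds with $K=C_1$.

Let $0<t_2-t_1\le h(t_2)^2/C_0$. For every unit vector $n$, the point $(c(t_1)+n,t_1)$ lies in the cell of $(c(t_2)+n,t_2)$, at scaled distance at most $C_0(t_2-t_1)^{1/2}/h(t_2)$. Therefore
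$$
|\mathbf a(t_2)-\mathbf a(t_1)|\le C_1\log(1/h(t_2))\,h(t_2)^{-\alpha}(t_2-t_1)^{\alpha/2}.
$$
For larger $t_2-t_1$ this follows from \eqref{force}. Since $\alpha\le1/20$, we conclude that
\begin{equation}\label{acc}
\|mH\mathbf a\|_{10}\le C_1(mH)^{9/10}\le C_1\sqrt H,\qquad |\mathbf a|_\alpha\le C_1h^{-1/16}.
\end{equation}

\subsection{Lower order estimates}

Near the ball we apply \eqref{S1} to $u-u_S$, and elsewhere to $u$. We also apply it to $\theta-1$. By \eqref{A3} and \eqref{acc}, the sources satisfy $\|f\|_{10}\le C_1$. Hence
\begin{equation}\label{low}
|u|_{3/2}+|\theta|_{3/2}\le C_1 .
\end{equation}

\step{Estimates of $w=u-U$:}
The field $w$ vanishes on both sides of the gap and solves \eqref{lin} with $G=0$ and
\begin{equation}\label{fw}
f=H^2\big(\cL U-\nabla p-\rho D_tU\big).
\end{equation}
By \eqref{zeta} and \eqref{A3},
$$
H^2|\cL U|\le C_0\sqrt H,\qquad H^2|\nabla p|\le C_1m,\qquad H^2\rho|D_tU|\le C_1(m+mH|\mathbf a|).
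$$
We apply Lemma \ref{gap} with $\beta=1/2$, $\delta=\delta_0$ and the weight $h_0+\sqrt H$, and we use \eqref{low} where $H\ge\delta_0$. This gives
\begin{equation}\label{w1}
|w|_{3/2}\le C_1(h_0+\sqrt H).
\end{equation}

\step{Estimates of $\theta-\Theta$:}
By \eqref{w1} and Section 4.1, $|H(\nabla u-b^{-1}\mathbf V\otimes e_3)|_{1/4}\le C_1\sqrt m$. For the gradient $b^{-1}\mathbf V\otimes e_3$, the viscous heating equals $\Lambda/b^2$. On the other hand, $\kappa\Delta\Theta=-\Lambda/b^2+O(H^{-3/2})$. So $\theta-\Theta$ solves \eqref{lin} with $G=0$ and
\begin{equation}\label{ft}
\begin{gathered}
c_vf=H^2\big(\bS:\nabla u+\kappa\Delta\Theta-p\dv u-c_v\rho D_t\Theta\big),\\
|f|_{1/4}\le C_1\sqrt m .
\end{gathered}
\end{equation}
Lemma \ref{gap}, with the weight $\sqrt{h_0}+\sqrt H$, gives
\begin{equation}\label{t1}
|\theta-\Theta|_{3/2}\le C_1\sqrt m .
\end{equation}

We can now remove the dependence on $K_1$:
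\begin{equation}\label{imp}
\theta^{-1}+|u|_{5/4}+|\theta|_{5/4}\le C_0 .
\end{equation}
Where $H\le h_0^{1/3}$, the right-hand sides of \eqref{w1} and \eqref{t1} are $o(1)$. There we also have $\Theta\ge1$ and $|(U,\Theta)|_{5/4}\le C_0+o(1)$, so \eqref{imp} holds.

Where $H\ge h_0^{1/3}$, the scaled length of $[0,T]$ is at most $C_0h_0/H^2=o(1)$. By \eqref{low}, the values of $u,\theta,\nabla_\xi u,\nabla_\xi\theta$ then differ by $o(1)$ from their initial values at a point at scaled distance $o(1)$. Hence their $\frac14$-H\"older quotients are at most $C_0+o(1)r^{-1/4}$ for pairs at distance at least $r$. For closer pairs they are at most $C_1r^{1/4}$, again by \eqref{low}. We choose first $r$ and then $h_0$ small, and \eqref{imp} follows.

\subsection{Higher order and tangential estimates}

We apply \eqref{S2} to the same functions. By \eqref{A4}, $|H^2\nabla p|_\alpha\le C_2m$. Together with \eqref{acc}, this shows that the source \eqref{fw} satisfies $|f|_\alpha\le C_2(h_0+\sqrt Hh^{-1/16})$. Using also \eqref{d3} and \eqref{w1}--\eqref{t1}, we obtain
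\begin{equation}\label{high1}
|w|_{2+\alpha}+|\theta-\Theta|_{2+\alpha}+\rho H^2|D_t(u,\theta)|\le C_2\big(\sqrt{h_0}+\sqrt Hh^{-1/16}\big).
\end{equation}
Where $H$ is bounded below we argue as for \eqref{low}. Thus, in the whole gas,
\begin{equation}\label{high2}
|u|_{2+\alpha}+|\theta|_{2+\alpha}\le C_2\big(1+\sqrt Hh^{-1/16}\big).
\end{equation}

\step{Estimates of $\bn u$:}
From now on
$$\Phi=\sqrt H\,h^{-1/16}+\sqrt{h_0}\,H^{1/4}.$$
We claim that
\begin{equation}\label{tan}
|H\bn u|_{1+\alpha}\le C_2\Phi .
\end{equation}
By \eqref{high2}, only small $H$ matters. Fix $j\in\{1,2\}$ and set
$$
Y=b\,\partial_j+g\,\partial_3,\qquad g=x_3\partial_jb .
$$
Then $Y\zeta=0$, so $Y$ is tangent to both sides of the gap. Moreover,
$$
|g|\le C_0H^{3/2},\qquad|\nabla(b,g)|+|D_tg|\le C_1\sqrt H,\qquad|\nabla^2(b,g)|+|D_tb|\le C_1 .
$$
Let $E_u$ and $E_\theta$ be the suprema of $|Yu|_{1+\alpha}/\Phi$ and $|Y\theta|_{1+\alpha}/\Phi$ over $\{H\le1/10\}$. Both are finite. For $\varphi=u$ or $\theta$ we have, in the sense of distributions,
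\begin{align*}
(\rho D_t-\A)Y\varphi={}&Y(\rho D_t-\A)\varphi+\mathrm I+\mathrm{II}+\mathrm{III},
\end{align*}
where
\begin{gather*}
\mathrm I=-(Y\ell)\rho D_t\varphi,\qquad \mathrm{III}=[Y,\A]\varphi,\\
\mathrm{II}=\rho\big(D_tb\,\partial_j\varphi+D_tg\,\partial_3\varphi-Yu\cdot\nabla\varphi\big).
\end{gather*}
By \eqref{A4}, $|Y\ell|_\alpha\le C_2H^{1/4}$. So \eqref{high1} gives $H^2|\mathrm I|\le C_2\Phi$. Since $b\,\partial_j\varphi=Y\varphi-g\,\partial_3\varphi$,
$$
H^2|\mathrm{II}|\le C_1m\big(|Y\varphi|+|Yu|+\sqrt H\big).
$$
By \eqref{high2},
$$H^2|\mathrm{III}|\le C_1H^2\big(\sqrt H|\nabla^2\varphi|+|\nabla\varphi|\big)\le C_2\Phi.$$

For $\varphi=u$, the remaining term is $-Y\nabla p=-\nabla Yp+O(\sqrt H|\nabla p|)$. We treat $\nabla Yp$ as the divergence term in \eqref{lin}. From $Yp=p(Y\ell+Y\theta/\theta)$,
$$
|HYp|_\alpha\le C_2m\big(H^{1/4}+E_\theta\Phi\big)\le C_2(1+mE_\theta)\Phi .
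$$
For $\varphi=\theta$, the remaining term satisfies
$$
H^2\big|Y(\bS:\nabla u-p\dv u)\big|\le C_2(1+E_u+mE_\theta)\Phi .
$$

The functions $Y\theta=Y(\theta-\Theta)$ and $Yw=Yu-YU$ vanish on the boundary. By \eqref{d3}, their norms $|\cdot|_{1+\alpha}$ at $t=0$ are at most $C_0\Phi$. The field $YU=\zeta\,\omega\times(be_j+ge_3)$ satisfies
$$|YU|_{1+\alpha}+H^2|(\rho D_t-\cL)YU|\le C_1H(1+|\mathbf a|)\le C_1\Phi.$$
We apply Lemma \ref{gap} with $\beta=\alpha$ to $Yw$ and $Y\theta$. We have $m\le3\delta$ where $H\le2\delta$, and we use \eqref{high2} where $H\ge\delta$. The result is
$$
E_u\le C_2\delta^{-1/2}+C_2\delta(E_u+E_\theta),\qquad
E_\theta\le C_2\delta^{-1/2}+C_2E_u+C_2\delta E_\theta,
$$
with $C_2$ independent of $\delta$. Fix $\delta$ small and take $h_0\le\delta$. Then $E_u+E_\theta\le C_2$. Finally $|g\,\partial_3u|_{1+\alpha}\le C_2\Phi$ by \eqref{high2}, which proves \eqref{tan}.

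\subsection{Estimates of the density}

The continuity equation gives
$$D_t\partial_i\ell=-\partial_i\dv u-\partial_iu\cdot\nabla\ell.$$
By \eqref{A4}, \eqref{high2} and \eqref{tan},
\begin{equation}\label{Dl}
|H^2D_t\nabla\ell|_\alpha\le C_2\big(1+\sqrt Hh^{-1/16}\big),\qquad |H^2D_t\bn\ell|_\alpha\le C_2\Phi .
\end{equation}

Fix a time $t$ and a particle path $X(\tau)$, $0\le\tau\le t$. Functions are evaluated along this path. We call the path \emph{inner} if $H(t)\le\sqrt{h_0}$, and \emph{outer} otherwise. By \eqref{DtH}, $|H(\tau)-H(t)|\le C_1h_0$. So $H(\tau)=(1+o(1))H(t)$ on an outer path, while on an inner path
\begin{equation}\label{inner}
H\le2\sqrt{h_0},\qquad V/4\le-D_tH\le2V,\qquad V/4\le-D_tb\le2V .
\end{equation}
In both cases $H(\tau)\ge H(t)/2$ and $\int_0^tH^{-13/8}d\tau\le C_0H(t)^{-5/8}$. We also have $H^{-11/8}\le2H(t)^{-5/8}h^{-3/4}$. With \eqref{hint}, these bounds give
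\begin{equation}\label{ints}
\int_0^t\Big(\frac\Phi H+H^{-3/4}\Big)d\tau=o(1),\qquad \int_0^t\Phi H^{-15/8}\,d\tau=o(1)\,H(t)^{-5/8}.
\end{equation}

\step{Estimates of $\bn\ell$:}
By \eqref{l0}, \eqref{Dl} and \eqref{ints}, on every path
\begin{equation}\label{hor}
|\bn\ell(t)|\le C_0H(0)^{-1/2}+o(1)H(t)^{-3/4}\le C_0H(t)^{-3/4}.
\end{equation}

\step{Estimates on outer paths:}
Here $\int_0^t(|\nabla u|+h^{-1/16}/H)\,d\tau=o(1)$. So $\rho$, and the distance to a neighbouring particle in the same cell, change only by factors $1+o(1)$. By \eqref{Dl} and \eqref{ints}, the quantities $H\nabla\ell$ and $H^{3/4}\bn\ell$ change by $o(1)$. The same is true of their scaled H\"older quotients between two such particles. In view of \eqref{l0}, the asserted pointwise and spatial H\"older bounds for the density hold on outer paths. In the next three steps the path is inner.

\step{Estimates of $\rho H$:}
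Let $q=\rho b$, and let $\mathfrak m(\bar x,t)=\int_0^b\rho\,dx_3$ be the mass of a column. Both ends of the column lie on material surfaces, so
$$\partial_t\mathfrak m=-\bn\cdot\int_0^b\rho\bar u\,dx_3.$$
With \eqref{tan} and \eqref{hor} this yields
$$
|\partial_t\log\mathfrak m|+|\bn\log\mathfrak m|\le C_2\big(\Phi/H+H^{-3/4}\big).
$$
By \eqref{ints}, $\mathfrak m$ changes along the path by a factor $1+o(1)$. The whole column lies in $\{H\le h_0^{1/3}\}$, so \eqref{A2} gives $e^{-1/2}\le q/\mathfrak m\le e^{1/2}$. Since $e<3$,
\begin{equation}\label{q}
1/3\le q(\tau)/q(t)\le3\qquad(0\le\tau\le t).
\end{equation}
By \eqref{inner}, $\max(h_0,H(t))\le H(0)\le H(t)+4h_0$. Thus $q(0)$ is comparable to $m(t)$, and
\begin{equation}\label{rho}
C_0^{-1}\le\rho H/m\le C_0 .
\end{equation}
In particular $q=o(1)$.

\step{Estimates of $\partial_3\ell$:}
The derivative $\partial_3\dv u$ is not covered by \eqref{tan}. We eliminate it with the vertical momentum equation. We have
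\begin{align*}
\rho D_tu_3+\partial_3p&=\nu\partial_3\dv u+\mu\bn\cdot(\bn u_3-\partial_3\bar u),\\
\rho D_t(\rho^{-1}\partial_3\ell)&=-\partial_3\dv u-\partial_3\bar u\cdot\bn\ell+(\bn\cdot\bar u)\partial_3\ell .
\end{align*}
Define
$$
W=u_3+\frac\nu\rho\partial_3\ell,\qquad\Gamma=u_3-\frac\nu\rho\partial_3\log\theta .
$$
Since $\partial_3p/\rho=(p/\nu)(W-\Gamma)$, the two identities combine to
\begin{equation}\label{W}
D_tW+\frac p\nu(W-\Gamma)=\frac{\mathcal E}\rho,
\end{equation}
where
$$
\mathcal E=\mu\bn\cdot(\bn u_3-\partial_3\bar u)-\nu\,\partial_3\bar u\cdot\bn\ell+\nu(\bn\cdot\bar u)\partial_3\ell .
$$
Every term of $\mathcal E$ contains a horizontal derivative. By \eqref{A4} and \eqref{tan},
\begin{equation}\label{E}
|H\mathcal E|_\alpha\le C_2\big(\Phi/H+H^{-3/4}\big).
\end{equation}
As $p>0$, equation \eqref{W} implies
$$
|W(t)|\le\max\Big(|W(0)|,\ \sup_{[0,t]}|\Gamma|\Big)+\int_0^t\frac{|\mathcal E|}\rho\,d\tau .
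$$
By \eqref{d2} and \eqref{t1}, $b|\partial_3\log\theta|\le1/8+o(1)$. Hence $q|\Gamma|\le\nu/8+o(1)$. By \eqref{l0}, $q(0)|W(0)|$ obeys the same bound. Now \eqref{ints}, \eqref{q} and \eqref{E} give $q(t)|W(t)|\le3\nu/8+o(1)$. Therefore
\begin{equation}\label{ver}
b|\partial_3\ell|\le3/8+o(1)\le2/5 .
\end{equation}

\step{H\"older estimates in space:}
Let $\tilde X$ be a second path with $\tilde X(t)$ in the cell of $(X(t),t)$. Write $[f]=f(X)-f(\tilde X)$, and put
$$
d(\tau)=\max\Big(|[\zeta]|,\ \epsilon_1\frac{|[\bar x]|}{b}\Big),
$$
where $b$ is evaluated on $X$ and $\epsilon_1$ is a small constant of the form $1/C_0$. There is $d_*=1/C_0$ such that, as long as $d\le d_*$, the point $\tilde X$ is in the cell of $X$. Within a cell, $d$ is comparable to $|[x]|/H$. If $d(t)\ge d_*$, the H\"older quotients are controlled by \eqref{hor} and \eqref{ver}. Otherwise, let $[\tau_0,t]$ be the maximal interval on which $d\le d_*$.

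On this interval we use $D_t\zeta=\zeta_t+U\cdot\nabla\zeta+w\cdot\nabla\zeta$ and $D_t\bar x=\zeta\bar u_S+\bar w$. By \eqref{Uzeta} and \eqref{w1},
$$
\Big|\frac{\mathrm d}{\mathrm d\tau}[\zeta]\Big|\le C_1\frac{h_0+\sqrt H}H\,d,\qquad
\Big|\frac{\mathrm d}{\mathrm d\tau}[\bar x]\Big|\le4M_0|[\zeta]|+C_1(h_0+\sqrt H)\,d .
$$
When the maximum defining $d$ is attained by its second entry, the decrease of $b$ contributes at least $Vd/(4b)$ to $\dot d$, by \eqref{inner}. We take $\epsilon_1=1/(16M_0^2)$, so that this outweighs the term $4M_0\epsilon_1d/b$. Also $h_0/H\le C_1p$. In both cases, for almost every $\tau$,
$$
\dot d\ge-C_*\big(p/\nu+h^{-1/2}\big)\,d ,
$$
where $C_*$ is a constant of type $C_1$. We now fix
\begin{equation}\label{alpha}
\alpha=\min\big(1/20,\ 1/(2C_*)\big).
\end{equation}
Put $\Pi(\tau)=\int_\tau^t(p/\nu)\,d\tau'$. Since $p\le C_1\sqrt{h_0}/H$, \eqref{inner} gives $\Pi(\tau)\le o(1)\log(H(\tau)/H(t))$. Thus, on $[\tau_0,t]$,
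\begin{equation}\label{dist}
d(\tau)^\alpha\le2e^{\Pi(\tau)/2}d(t)^\alpha\le2\big(H(\tau)/H(t)\big)^{1/8}d(t)^\alpha .
\end{equation}

At time $\tau_0$ we have
$$
H^{3/4}|[\bn\ell]|+q|[W]|\le C_1d^\alpha .
$$
This follows from \eqref{l0} if $\tau_0=0$, and from the pointwise bounds if $d(\tau_0)=d_*$. Integrating the second estimate in \eqref{Dl} and using \eqref{ints} and \eqref{dist}, we obtain
\begin{equation}\label{H1}
|[\bn\ell](t)|\le(C_1+o(1))\,H(t)^{-3/4}d(t)^\alpha .
\end{equation}

Next, we subtract the equations \eqref{W} on the two paths:
$$
\frac{\mathrm d}{\mathrm d\tau}[W]+\frac p\nu[W]=\frac1\nu[p\Gamma]-\frac1\nu W(\tilde X)[p]+[\mathcal E/\rho].
$$
By \eqref{A3}, $q|\Gamma|_{1/4}+q|W(\tilde X)|\le C_1$ and $|p|_{1/4}\le C_1p$. By \eqref{q} and \eqref{E}, the right-hand side, multiplied by $q(t)$, is therefore bounded by
$$\big(C_1p+C_2\Phi/H+C_2H^{-3/4}\big)\,d^\alpha.$$
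The integrating factor is $e^{-\Pi}$, and $\int_0^t(p/\nu)e^{-\Pi/2}\,d\tau\le2$. So \eqref{ints} and \eqref{dist} give $q(t)|[W](t)|\le(C_1+o(1))d(t)^\alpha$. Since $\nu\partial_3\ell=\rho(W-u_3)$, it follows that
\begin{equation}\label{H2}
H(t)\,|[\partial_3\ell](t)|\le C_1d(t)^\alpha .
\end{equation}

\step{H\"older estimates in time:}
Take two points in the cell of any $P_*$, at times $t_1<t_2$, and put $\sigma=(t_2-t_1)/H_*=m_*(s_2-s_1)$. We have $\sigma\le m_*$ and $\sigma\le C_0h_0/H_*$, so
$$\sigma\le C_0\min\big(\sqrt{h_0},\ s_2-s_1\big).$$
Follow the particle through the later point back to time $t_1$. It moves a scaled distance at most $C_0\sigma$. By \eqref{hint} and \eqref{Dl}, both $H_*\nabla\ell$ and $H_*^{3/4}\bn\ell$ change by at most
$$C_2\sigma^{15/16}=o(1)(s_2-s_1)^{1/2}.$$
The spatial H\"older bounds at time $t_1$ now give
\begin{equation}\label{H3}
|H\nabla\ell|_\alpha+H^{-1/4}|H\bn\ell|_\alpha\le C_1 .
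\end{equation}

\begin{proof}[\textbf{Proof of Proposition \ref{prop}}]
The improvement of \eqref{A1} follows from \eqref{force}, and that of \eqref{A4} is \eqref{H3}. The improvements of \eqref{A2} and \eqref{A3} follow from \eqref{imp}, \eqref{hor}, \eqref{rho}, \eqref{ver} and the estimates on outer paths.
\end{proof}

\section{Existence and uniqueness proofs}

We first solve the problem for a short time, and then use Proposition \ref{prop} to continue the solution up to the contact.

\subsection{Local solutions}

The next lemma uses the standard Lagrangian fixed point argument; compare \cite{Tan,LY,HMTT}.

\begin{Lem}\label{local}
Let $0<\alpha\le1/2$ and $\overline{\B(0)}\subset\Omega$. Let $\rho_0\in C^{1+\alpha}$ and $u_0,\theta_0\in C^{2+\alpha}$ be compatible data, with $\rho_0,\theta_0>0$ on $\overline{\F(0)}$. Then there is a unique classical solution with exponent $\alpha$ on some interval $[0,T]$. The time $T$ is bounded below in terms of the norms of the data and of positive lower bounds for $\rho_0$, $\theta_0$ and $\operatorname{dist}(\B(0),\partial\Omega)$.
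\end{Lem}

\begin{proof}
Write \eqref{Lag} as
\begin{equation}\label{fix}
\rho_0v_t-\cL v=N_1(v,\vartheta),\qquad c_v\rho_0\vartheta_t-\kappa\Delta\vartheta=N_2(v,\vartheta).
\end{equation}
The terms of $N_1$ and $N_2$ are of two kinds. Some are second derivatives of $(v,\vartheta)$ multiplied by a smooth function of $D\eta$ which vanishes at the identity. The others are smooth functions of $\rho_0$, $D\rho_0$ and
$$Z=(D\eta,D^2\eta,Dv,\vartheta,D\vartheta).$$
The force and torque, pulled back to $\partial\B(0)$, are integrals of functions of the second kind, since $n$ can be expressed through $D\eta$.

Let $X_T$ be the set of $(\tilde v,\tilde\vartheta)\in C^{2+\alpha,1+\alpha/2}$ with initial value $(u_0,\theta_0)$ and norm at most $M_1$. For such a pair we compute the flow map, $N_1$, $N_2$, the force and the torque. Newton's laws then give $c,\omega,O$, and hence boundary values for $v$. We solve the resulting linear Dirichlet problems \eqref{fix}. They satisfy the compatibility conditions, because their data at $t=0$ are the prescribed ones. By \cite{Sol}, they have a unique solution in $C^{2+\alpha,1+\alpha/2}$, with an estimate uniform for $T\le1$.

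On $X_T$, interpolation shows that $Z-Z|_{t=0}$ is $O(T^{1/4})$ in $C^{\alpha,\alpha/2}$. It also shows that $(\tilde v,\tilde\vartheta)\mapsto Z$ has Lipschitz constant $O(T^{1/4})$ into this space. The same follows for $N_1,N_2$, and for $(\ddot c,\dot\omega)$ in $C^{\alpha/2}$. We choose $M_1$ large in terms of the data, and then $T$ small. The solution map is then a contraction of $X_T$.

At the fixed point, $\eta$ is the identity on $\partial\Omega$ and a rigid motion on $\partial\B(0)$. It is also $C^1$-close to the identity, so it is a diffeomorphism onto $\overline{\F(t)}$. The temperature stays positive for small $T$. Any two classical solutions lie in a common $X_T$ for a short time, and repeating this observation gives uniqueness.
\end{proof}

\subsection{Continuation up to the contact}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $K_1$ be a large multiple of the constant $C_0$ in Proposition \ref{prop}. This determines $\alpha$ and $C_1$. Let $K_2$ be a large multiple of $C_1$. Take $h_*$ so small that the proposition applies and $C_1h_0\log(1/h_0)<1/(4M_0)$ for all $h_0\le h_*$. Let $[0,T_*)$ be the maximal interval of existence given by Lemma \ref{local}.

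By \eqref{d3} and \eqref{l0}, the improved forms of \eqref{A1}--\eqref{A4} hold at $t=0$. Suppose that they hold on $[0,T]$ with $T<T_*$. The quantities in \eqref{A1} and \eqref{A2} are continuous. The functions $u,\theta$ are smoother than \eqref{A3} requires, and $(\nabla\ell)\circ\eta$ is Lipschitz in time with values in $C^\alpha$. So on a slightly longer interval the bounds for the left-hand sides of \eqref{A3} and \eqref{A4} grow at most by a fixed factor, which comes from covering a cell by neighbouring cells. Hence \eqref{A1}--\eqref{A4} hold there, and Proposition \ref{prop} improves them again. It follows that they hold on all of $[0,T_*)$.

In particular $\dot h\le-V/2$, so $T_*\le2h_0/V$. The bounds \eqref{bounds} follow from \eqref{A3} and \eqref{force}.

Suppose that $h$ had a positive limit at $T_*$. The ball would then stay away from $\partial\Omega$. By \eqref{A3}, \eqref{A4} and \eqref{high2}, the norms and lower bounds in Lemma \ref{local} would be controlled uniformly for $t<T_*$. A classical solution provides compatible data at each time, so the solution would extend beyond $T_*$. This is a contradiction, and therefore $h(t)\to0$.

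Finally, \eqref{force} gives $\int_0^{T_*}|\ddot c|\,dt\le Ch_0\log(1/h_0)$. Thus $\dot h$ has a limit at $T_*$, and \eqref{hit} follows after decreasing $h_*$ if necessary.
\end{proof}

\end{document}
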